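\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\mathop{\mathbf{E}}\nolimits}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\normalg}[1]{\lVert#1\rVert_{\rm A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fc}{\mathfrak{c}}
\renewcommand{\hat}{\widehat}

\title{Sawtooth functions and the Littlewood problem modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sawtooth function on $\ZZ/p\ZZ$ is the fractional part of $(ax+b)/p$, where $a\ne0$. Its Fourier algebra norm has order $\log p$. We show that these functions account for all sets of logarithmic norm. If $A$ is a set of $N$ residues whose indicator has norm at most $K\log N$, then outside a set of at most $N^\eps$ points,
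\[\one_A=c+\sum_{i=1}^L\pm\psi_i,\]
where $c$ is a constant, the $\psi_i$ are sawtooth functions, and $L$ is bounded in terms of $K$ and $\eps$. This solves the inverse Littlewood problem modulo a prime. In contrast with the integers, arithmetic progressions do not suffice. We deduce an asymptotic answer to the Littlewood--Gowers problem: the least norm of a set of $(p-1)/2$ residues is $(1/\pi+o(1))\log p$.
\end{abstract}

\section{Introduction}

In 1981, S.~V.~Konyagin~\cite{Kon} and, independently, O.~C.~McGehee, L.~Pigno, and B.~Smith~\cite{MPS} proved Littlewood's conjecture that the exponential sum of a set of $N$ integers has $L^1$ norm at least $c\log N$. Arithmetic progressions attain this order, and B.~Green~\cite{Gre} asked for a description of all sets whose norm is at most $K\log N$. Precise conjectures were made by G.~Petridis~\cite{Pet} and by T.~F.~Bloom and Green~\cite{BG}. Recently A.~E.~Alsalem~\cite{Als} proved that the indicator of such a set agrees, outside $o(N)$ points, with a signed sum of $O_K(1)$ indicators of progressions, and that the least norm is $(4/\pi^2+o(1))\log N$.

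Much less is known in the group $G=\ZZ/p\ZZ$, where $p$ is an odd prime. The test functions of \cite{MPS} and \cite{BG} are built from initial segments of the set, and $G$ has no order. For $f:G\to\RR$, let
\[\normalg f=\frac1p\sum_{m\in G}\Bigl|\sum_{x\in G}f(x)e^{2\pi i mx/p}\Bigr|\]
be the Fourier algebra norm. The first part of the following problem is known as the Littlewood--Gowers problem~\cite{GK,San}. The second is Green's question in this setting.

\begin{problem}\label{prob}
How small can $\normalg{\one_A}$ be when $A\subseteq G$ has $(p-1)/2$ elements? Which sets $A\subseteq G$ satisfy $\normalg{\one_A}\le K\log|A|$?
\end{problem}

For the first part, Green and Konyagin~\cite{GK} proved the lower bound $(\log p)^{1/3-o(1)}$, and T.~Sanders~\cite{San} improved it to $(\log p)^{1/2-o(1)}$. This is the best published bound that we know. For very sparse sets, Konyagin and I.~D.~Shkredov~\cite{KS} obtained the bound $c\log|A|$ by transferring the question to the integers.

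\paragraph{Sawtooth functions.}
For $a\in G$ and $r\in G\setminus\{0\}$, the \emph{sawtooth function} $\psi_{a,r}$ of \emph{step} $r$ is given by
\[\psi_{a,r}(a+tr)=t/p\qquad(0\le t<p).\]
Its norm is $\frac1\pi\log p+O(1)$. The progression $\{a,a+r,\ldots,a+(n-1)r\}$ has indicator $n/p+\psi_{a+nr,r}-\psi_{a,r}$. There are other boolean combinations as well. Let $b=\lfloor\sqrt p\rfloor$ and write $\{\cdot\}$ for the fractional part. The \emph{carry set} $A_0$, which consists of those $x$ with $\{x/p\}+\{bx/p\}\ge1$, has
\[\one_{A_0}(x)=\{x/p\}+\{bx/p\}-\{(b+1)x/p\}.\]
It therefore has $(p-1)/2$ elements and norm $O(\log p)$. Our main result says that every set of logarithmic norm is assembled in this way.

\begin{theorem}[Main theorem]\label{main}
For all $K\ge1$ and $\eps>0$ there is an $L$ with the following property. If $A\subseteq G$ has $N\ge2$ elements and $\normalg{\one_A}\le K\log N$, then there is an integer-valued function $S$, equal to a constant plus a signed sum of at most $L$ sawtooth functions, such that
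\[\sum_{x\in G}|\one_A(x)-S(x)|\le N^\eps.\]
\end{theorem}

From this we obtain the sharp constants, and we find that progressions suffice for sparse sets but not for dense ones.

\begin{theorem}\label{cons}
Let $A\subseteq G$ have $N\le p/2$ elements.
\begin{itemize}
\item[i)] As $N\to\infty$, uniformly in $p$, we have $\normalg{\one_A}\ge(1/\pi-o(1))\log N$. If also $N/p\to0$, then $\normalg{\one_A}\ge(4/\pi^2-o(1))\log N$.
\item[ii)] If $N/p$ is small enough in terms of $K$ and $\eps$, then in Theorem~\ref{main} one may take $S$ to be a signed sum of $O_{K,\eps}(1)$ indicators of arithmetic progressions.
\item[iii)] The indicator of the carry set does not agree with a signed sum of boundedly many indicators of progressions outside $o(p)$ points.
\end{itemize}
\end{theorem}

An interval of length $(p-1)/2$ has norm $\frac1\pi\log p+O(1)$, so both parts of Problem~\ref{prob} are answered. Intervals also attain the second constant in (i).

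\paragraph{Steady averages.}
The proof is organized around an idea from the work of M.~K.~Goh and H.~Hatami on idempotent Schur multipliers~\cite{GH}. They showed that a bounded set of vectors in a Hilbert space has a large subset on which every bounded functional is nearly constant. Averaging over such a subset respects pointwise operations such as rounding, and subtracting the average lowers a norm, so the step can be repeated only boundedly often.

A norm of size $K\log N$ is too large for this to be applied directly. We apply it to those Fourier coefficients that have a given order of magnitude $\lambda$, whose contribution to the norm is $O(K)$ for a typical $\lambda$. This splits off boundedly many almost invariant functions (Section~2). An entropy argument takes the place of the missing order and disposes of the remainder (Section~3). It follows that a bounded number of difference operators nearly annihilate $\one_A$, and we integrate them one at a time (Section~4).

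\paragraph{Definitions and notation.}
Functions on $G$ are real-valued. We write $\norm v$, $\norm v_1$, and $\norm v_\infty$ for the $\ell^2$, $\ell^1$, and supremum norms with respect to counting measure. We put $T_dv(x)=v(x-d)$ and $\Delta_d=1-T_d$. Let $e(t)=e^{2\pi it}$, and for $\theta\in\hat G=\frac1p\ZZ/\ZZ$ let $\hat v(\theta)=\sum_xv(x)e(x\theta)$. Integrals, measures, and convolutions on $\hat G$ refer to the uniform probability measure. Thus $\normalg v=\int|\hat v|$ and $\norm v^2=\int|\hat v|^2$. If $\chi$ is a real even function on $\hat G$, then $\chi[v]$ is the function with transform $\chi\hat v$. For a symmetric set $\Gamma$ we write $v_\Gamma=\one_\Gamma[v]$.

Implied constants are absolute unless subscripts say otherwise. Several proofs consider a sequence of counterexamples. We then fix a nonprincipal ultrafilter and suppress the index. Limits and the symbols $O$ and $o$ are taken along the ultrafilter, and \emph{fixed} means independent of the index. The symbol $\ll$ always hides an absolute constant.

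\section{Steady random variables}

Let $\lambda>0$, and let $\rho$ be an even function on $\hat G$ with $0\le\rho\le\lambda$ and $\int\rho\le1$. Let $\cB$ be the set of functions $v$ with $|\hat v|\le\rho$. It is convex and invariant under translation and reflection, and its members satisfy $\norm v_\infty\le1$ and $\norm v^2\le\lambda$.

A random element $d$ of $G$ is \emph{$\eta$-steady} if
\[\ex\bigl|v(d)-\ex v(d)\bigr|\le\eta\qquad\hbox{for all }v\in\cB.\]
If $d$ and $d'$ are independent, and are $\eta$-steady and $\eta'$-steady respectively, then $d\pm d'$ is $(\eta+\eta')$-steady. One sees this by averaging over one variable at a time. For nonempty $S\subseteq G$, put $m_S(\theta)=\ex_{y\in S}e(y\theta)$. The next lemma is our form of \cite[Propositions 3.1 and 3.2]{GH}.

\begin{lemma}\label{steady}
Every nonempty $Y\subseteq G$ has a subset $S$ with $|S|\ge e^{-1/\eta^2}|Y|$ such that a uniformly random element of $S$ is $\eta$-steady.
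\end{lemma}

\begin{proof}
Write $|m|_\rho^2=\int|m|^2\rho$, and choose $S\subseteq Y$ to maximize $|m_S|_\rho^2+\eta^2\log|S|$. Comparison with $Y$ gives the bound on $|S|$. Given $v\in\cB$, split $S$ into at most two parts $S_i$, of relative sizes $p_i$, on each of which $v-\ex_Sv$ has constant sign. By maximality,
\[\sum_ip_i|m_{S_i}-m_S|_\rho^2=\sum_ip_i|m_{S_i}|_\rho^2-|m_S|_\rho^2\le\eta^2\sum_ip_i\log\frac1{p_i}\le\eta^2.\]
Hence $\ex_S|v-\ex_Sv|=\sum_ip_i|\ex_{S_i}v-\ex_Sv|\le\sum_ip_i|m_{S_i}-m_S|_\rho\le\eta$.
\end{proof}

We call $d$ \emph{$\eta$-regular} if it is $\eta$-steady, its characteristic function $\chi(\theta)=\ex e(d\theta)$ takes values in $[0,1]$, and $\int\chi(1-\chi)\rho\le\eta$. Averaging over such a $d$ is nearly a projection. After boundedly many of these averages have been subtracted, what remains is thinly spread.

\begin{proposition}\label{regular}
Let $\tau,\eta\in(0,1)$. There are $\eta$-regular random variables $d_1,\ldots,d_j$ with $j\le10/\tau$, each taking any given value with probability $O_{\tau,\eta}(1/\lambda)$, such that the following holds. If $\chi_i$ is the characteristic function of $d_i$ and $\Pi=\prod_i(1-\chi_i)$, then
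\begin{equation}\label{fourth}
\sum_xv(x)^4\le6\tau\lambda\qquad\hbox{whenever }|\hat v|\le\Pi\rho.
\end{equation}
\end{proposition}

\begin{proof}
We add variables one at a time, starting from $\Pi=1$. Suppose first that $\int|m_Y|^2\Pi\rho\le\tau$ for every set $Y$ with $|Y|\ge\tau\lambda$. If $|\hat v|\le\Pi\rho$, then $|\ex_Yv|\le\sqrt\tau$ for every such $Y$. So $|v|\le2\sqrt\tau$ outside at most $2\tau\lambda$ points, and \eqref{fourth} follows.

Otherwise, take a set $Y$ for which this fails. It suffices to find an $\eta$-regular $d$, with the stated bound on its probabilities, such that $\int\chi\Pi\rho\ge\tau/10$. Adding this variable lowers $\int\Pi\rho$ by at least $\tau/10$.

Define $b\in\cB$ by $\hat b=\Pi\rho$, so that $\ex_{y,y'\in Y}b(y-y')>\tau$. At least $\tau|Y|/2$ elements $y\in Y$ have $\ex_{y'\in Y}b(y-y')\ge\tau/2$. Apply Lemma~\ref{steady} to these elements, with a small parameter $\eta'$, to obtain a set $S$. From now on $y$ and $y'$ are independent and uniform in $S$. Put $V(x)=\ex b(x+y)$, and
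\[X_0=\{V\ge\tau/4\},\qquad X=\{V\ge\tau/8\},\qquad Z=\{b\ge\tau/16\}.\]
The mean of $V$ on $-Y$ is at least $\tau/2$, so $|X_0|\ge\tau^2\lambda/4$. The sets $X$ and $Z$ have $O_\tau(\lambda)$ elements, because $V,b\in\cB$. For $x\in X$, steadiness gives $\Pr[x+y\notin Z]\le16\eta'/\tau$. Substituting $z=x+y$ when this point lies in $Z$, and using steadiness again, we obtain
\[\sum_{x\in X}\ex|V(x+y-y')-V(x)|\le\frac{32\eta'}\tau|X|+\sum_{z\in Z}\ex|V(z-y')-V(z-y)|=O_\tau(\eta'\lambda).\]

Consider the random walk $x_0,x_1,\ldots$ that starts uniformly in $X_0$ and has independent steps distributed as $y-y'$. No $x_i$ takes any value with probability above $1/|X_0|$, so
\[\ex\sum_{i<k}\one_X(x_i)|V(x_{i+1})-V(x_i)|=O_\tau(k\eta').\]
If $x_k\notin X$, then the sum is at least $\tau/8$. Hence $x_k\in X$ with probability $1-O_\tau(k\eta')$. When $k\eta'$ is small enough in terms of $\tau$, this gives
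\[\frac\tau{10}\le\ex V(x_k)\le\int|m_S|^{2k}\Pi\rho.\]
By telescoping, some $k=2^i$ with $0\le i\le1/\eta$ has $\int(|m_S|^{2k}-|m_S|^{4k})\rho\le\eta$. Take $d=x_k-x_0$. Its characteristic function is $|m_S|^{2k}$, it is $2k\eta'$-steady, and it takes no value with probability above $1/|S|$. It remains to choose $\eta'$ small enough in terms of $\tau$ and $\eta$.
\end{proof}

\section{An entropy bound for integer-valued functions}

If $\phi+u$ and $g$ are integer-valued, then $g*\phi$ determines $g*u$ modulo $1$. When $\hat\phi$ has small support, $g*\phi$ carries little information about $g$. We shall use this to show that $u$, too, is close modulo $1$ to a function with small Fourier support. To measure the information, put
\[\cE_t(\phi)=\int_{\{\hat\phi\ne0\}}\log\bigl(e+|\hat\phi|^2/t^2\bigr)\qquad(t>0).\]
This is at least the measure of the support of $\hat\phi$, and it is nonincreasing in $t$. If $0<\eps\le1/e$ and $\Gamma$ has measure at most $\kappa$, then
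\begin{equation}\label{Eprops}
\begin{gathered}
\cE_{\eps t}(\phi)\le3\log(1/\eps)\cE_t(\phi),\qquad
\cE_t(\phi+\phi')\le3\cE_t(\phi)+3\cE_t(\phi'),\\
\cE_t(b_\Gamma)\le\kappa\log\bigl(e+\norm b^2/(\kappa t^2)\bigr).
\end{gathered}
\end{equation}
The first two inequalities hold pointwise, and the last is Jensen's inequality.

For $w\ne0$, let $k_w(x)=\langle T_xw,w\rangle/\norm w^2$. Then $|k_w|\le1$ and $\hat{k_w}=|\hat w|^2/\norm w^2$. Given a function $b$ and $\kappa>0$, let $t\ge0$ be least such that $\Gamma=\{|\hat b|>t\}$ has measure at most $\kappa$, and define $w$ by $\hat w=\min(|\hat b|,t)$. We call $(\Gamma,w)$ the \emph{$\kappa$-truncation} of $b$. Minimality of $t$ gives $\norm w^2\ge\kappa t^2$, and so
\begin{equation}\label{trunc}
\norm{b-b_\Gamma}\le\norm w,\qquad\hbox{and}\qquad\norm{k_w}^2\le1/\kappa\quad\hbox{if }w\ne0.
\end{equation}

We must also allow a third summand $z$, which will be the sum of the averages from Section~2. Let $R\ge1$ and put $c_R(x)=\cosh(20Rx)-1$. A finite nonempty family $(y_\alpha)_{\alpha\in Q}$ in $G$ is an \emph{$(R,\omega)$-screen} for $(z,u,w)$ if
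\begin{itemize}
\item[i)] there are functions $z_\alpha$ with $\norm{z_\alpha-T_{y_\alpha}z}\le\omega$ such that $\sum_\alpha\gamma_\alpha z_\alpha$ ranges over at most $\exp(e^{-R}|Q|/16)$ functions as $\gamma$ ranges over $\{-1,0,1\}^Q$;
\item[ii)] $\bigl\lVert\sin(2\pi\sum_\alpha\gamma_\alpha T_{y_\alpha}u)-\sum_\alpha\gamma_\alpha T_{y_\alpha}\sin(2\pi u)\bigr\rVert\le\omega$ for every such $\gamma$; and
\item[iii)] $\sum_{\alpha'\ne\alpha}c_R\bigl(k_w(y_\alpha-y_{\alpha'})\bigr)\le1$ for every $\alpha$.
\end{itemize}
When $z=0$, a single point is an $(R,0)$-screen.

\begin{proposition}\label{entropy}
Let $\phi+z+u$ be integer-valued, let $w\ne0$ and $|\hat w|\le|\hat b|$, and suppose that $(z,u,w)$ has an $(R,\omega)$-screen. If $\delta,t>0$ satisfy
\begin{equation}\label{hyp}
\delta\norm u^2\le1,\qquad\cE_t(\phi)\le\frac{R\delta}8,\qquad\delta\sum_xc_R\bigl(k_w(x)\bigr)\le R,
\end{equation}
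then
\[\norm w^2\ll\delta\norm u^4+t^2\cE_t(\phi)+\norm{b-\sin(2\pi u)}^2+e^R\omega^2.\]
\end{proposition}

\begin{proof}
\emph{A random function.} Take a large integer $n$. Independently for each $i\le n$, declare $i$ present with probability $p\delta e^R/(n|Q|)$, and choose $x_i\in G$ uniformly. Denote these choices by $\Omega$. A \emph{site} is a pair $\nu=(i,\alpha)$ with $i$ present and $\alpha\in Q$, and its location is $y_\nu=x_i+y_\alpha$. Give each site an independent coefficient $\gamma_\nu$, equal to each of $\pm1$ with probability $e^{-R}/2$ and to $0$ otherwise. Let $g_i=\sum_\nu\gamma_\nu\one_{\{y_\nu\}}$, summed over the sites belonging to $i$, and let $g=\sum_ig_i$.

The functions $g_i$ are independent and symmetric, and the expected number of sites is $p\delta e^R$. The covariance matrix of $g$ is $\delta$ times the identity. In particular, $\ex\norm{g*v}^2=p\delta\norm v^2$ for every $v$.

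\emph{A message.} Let $W$ be an independent centred Gaussian vector in the space of functions whose transform vanishes wherever $\hat\phi$ does, with covariance $\delta t^2$ times the identity. The message $\cM$ consists of $\Omega$, the function $g*\phi+W$, and the function $\sum_\alpha\gamma_{i,\alpha}z_\alpha$ for each present $i$. Gaussians maximize entropy for a given covariance~\cite{CT}, so the mutual information between $(\Omega,\gamma)$ and $g*\phi+W$ is at most $\frac p2\int\log(1+|\hat\phi|^2/t^2)$. By (i), the remaining functions have entropy at most $p\delta/16$ given $\Omega$. Hence
\begin{equation}\label{info}
I(\gamma;\cM\mid\Omega)\le\frac p2\cE_t(\phi)+\frac{p\delta}{16}\le\frac{Rp\delta}8.
\end{equation}
Write $\bar\gamma_\nu$ and $\bar g$ for conditional expectations given $\cM$. We estimate $\ex\norm{(g-\bar g)*w}^2$ from both sides.

\emph{The upper bound.} Let $X_i$ be independent symmetric real random variables, with partial sums $S_i$ and total variance $\sigma^2\le4\pi^2$. Then $\sin(\sum X_i)-\sum\sin X_i=\sum D_i$, where
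\begin{equation}\label{tele}
D_i=\sin S_{i-1}(\cos X_i-1)+\sin X_i(\cos S_{i-1}-1).
\end{equation}
We have $|D_i|\le2|S_{i-1}X_i|$, and the mean of $D_i$ given $X_1,\ldots,X_{i-1}$ has absolute value at most $|S_{i-1}|\ex X_i^2$. Subtracting these means leaves orthogonal terms. So $\sum D_i$ has $L^2$ norm at most $2\sigma^2+\sigma^3\ll\sigma^2$.

Put $s=\sin(2\pi u)$. For each $x$, apply this estimate to $X_i=2\pi(g_i*u)(x)$, for which $\sigma^2=4\pi^2\delta\norm u^2$. The functions $\sin(2\pi g_i*u)-g_i*s$ are independent and symmetric. They vanish unless $i$ is present, and by (ii) they have norm at most $\omega$. Therefore
\[\ex\norm{\sin(2\pi g*u)-g*s}^2\ll p\delta^2\norm u^4+p\delta e^R\omega^2.\]
By integrality, $\sin(2\pi g*u)=-\sin\bigl(2\pi(g*\phi+g*z)\bigr)$. The message determines $g*\phi$ with mean square error $\ex\norm W^2\le p\delta t^2\cE_t(\phi)$. By (i), it determines $g*z$ with mean square error at most $p\delta\omega^2$. Conditional expectation is the best predictor in mean square, so
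\[\ex\norm{(g-\bar g)*s}^2\ll p\delta\bigl(\delta\norm u^4+t^2\cE_t(\phi)+e^R\omega^2\bigr).\]
Moreover, $\norm{(g-\bar g)*w}\le\norm{(g-\bar g)*b}$ and $\ex\norm{(g-\bar g)*(b-s)}^2\le p\delta\norm{b-s}^2$. It thus suffices to prove that $\ex\norm{(g-\bar g)*w}^2\ge p\delta\norm w^2/2$.

\emph{The lower bound.} Put $\zeta_\nu=\sum_{\nu'\ne\nu}\gamma_{\nu'}k_w(y_\nu-y_{\nu'})$. Then
\begin{equation}\label{expand}
\begin{aligned}
\ex\norm{(g-\bar g)*w}^2&=\ex\norm{g*w}^2-\ex\langle g*w,\bar g*w\rangle\\
&=\norm w^2\Bigl(p\delta-\ex\sum_\nu\bar\gamma_\nu^2-\ex\sum_\nu\bar\gamma_\nu\zeta_\nu\Bigr).
\end{aligned}
\end{equation}
By the Gibbs variational inequality, the law of $\gamma_\nu$ given $\cM$ has relative entropy at least $a\bar\gamma_\nu-e^{-R}(\cosh a-1)$ with respect to its original law, for every real $a$. With $a=R\bar\gamma_\nu$ this is at least $(R-\frac12)\bar\gamma_\nu^2\ge R\bar\gamma_\nu^2/2$. The $\gamma_\nu$ are independent given $\Omega$, so the expected sum of these relative entropies is at most $I(\gamma;\cM\mid\Omega)$. By \eqref{info}, we have $\ex\sum_\nu\bar\gamma_\nu^2\le p\delta/4$.

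For the last term, condition on $\Omega$, and let $\gamma'$ be a conditionally independent copy of $\gamma$ given $\cM$. Then
\[\ex\bar\gamma_\nu\zeta_\nu=\ex\gamma'_\nu\zeta_\nu\le e^{-R}\ex\bigl[|\zeta_\nu|\bigm|\gamma'_\nu\ne0\bigr].\]
Let $B_\nu=e^{-R}\sum_{\nu'\ne\nu}c_R(k_w(y_\nu-y_{\nu'}))$, so that $\ex e^{20R|\zeta_\nu|}\le2e^{B_\nu}$. The event $\gamma'_\nu\ne0$ has probability $e^{-R}$. By Jensen's inequality,
\[\ex\bigl[|\zeta_\nu|\bigm|\gamma'_\nu\ne0\bigr]\le\frac{R+1+B_\nu}{20R}.\]
Now average over $\Omega$. The sites that belong to the same $i$ as $\nu$ contribute at most $1$ to $B_\nu$, by (iii). The others contribute at most $R$ on average, by \eqref{hyp}. Hence $\ex\sum_\nu\bar\gamma_\nu\zeta_\nu\le p\delta/5$, and \eqref{expand} gives the required bound.
\end{proof}

We say that a pair $(\phi,u)$ is \emph{$\eps$-small at scale $\lambda$} if $\cE_\lambda(\phi)\le\eps/\lambda$ and $\norm u^2\le\eps\lambda$. Let $\eps_0>0$ be a sufficiently small absolute constant. Below this threshold, smallness improves itself.

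\begin{lemma}\label{improve}
Let $\phi+z+u$ be integer-valued, and let $(\phi,u)$ be $\eps$-small at scale $\lambda$, where $\eps\le\eps_0$. Let $(\Gamma,w)$ be the $\kappa$-truncation of $s=\sin(2\pi u)$, where $\kappa=24\cosh(20)\,\eps\log(1/\eps)/\lambda$. Suppose that either $\norm w^2\le\eps^3\lambda$, or $(z,u,w)$ has a $(1,\omega)$-screen with $\omega^2\le\eps^3\lambda$. Then for every $q:G\to\frac12\ZZ$ with $\norm{u-q}_\infty\le3/8$, the pair
\[\phi'=2\phi+s_\Gamma/\pi,\qquad u'=2u-2q-s_\Gamma/\pi\]
is $\eps^{3/2}$-small at scale $\eps\lambda$. Moreover, $\norm q\le4\norm u$.
\end{lemma}

\begin{proof}
Put $\ell=\log(1/\eps)$. By \eqref{Eprops} and \eqref{trunc}, and since $c_1(x)\le x^2\cosh20$ for $|x|\le1$, the conditions \eqref{hyp} hold with $R=1$, $\delta=24\eps\ell/\lambda$, and $t=\eps\lambda$ whenever $w\ne0$. If there is a screen, we apply Proposition~\ref{entropy} with $b=s$. In either case,
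\[\norm{s-s_\Gamma}^2\le\norm w^2\ll\eps^3\ell\lambda.\]
We also have $\norm{s_\Gamma}_\infty^2\le\kappa\norm s^2\ll\eps^2\ell$.

At every point, $|u-q|\ll|s|$. Where $q\ne0$ we have $|u|\ge1/8$, which gives $|q|\le4|u|$. Considering the cases $q=0$ and $q\ne0$ separately, we find that
\[|u-q-s/(2\pi)|\ll|s|\min(1,|u|).\]
Hence $\norm{u'}^2\ll\norm{s-s_\Gamma}^2+\norm{s_\Gamma}_\infty^2\norm u^2\ll\eps^3\ell\lambda$. Finally, \eqref{Eprops} gives $\cE_{\eps\lambda}(\phi')\ll\eps\ell^2/\lambda$. These bounds suffice when $\eps_0$ is small.
\end{proof}

\begin{proposition}\label{gap}
If $f=\phi+u$ is integer-valued and $(\phi,u)$ is $\eps_0$-small at a scale $\lambda\ge1$, then $\norm{f-c}^2\le\lambda$ for some constant $c$.
\end{proposition}

\begin{proof}
Iterate Lemma~\ref{improve} with $z=0$. We obtain integer-valued functions $f_i=\phi_i+u_i$ with $f_0=f$ and $f_{i+1}=2f_i-2q_i$. The pair $(\phi_i,u_i)$ is $\eps_i$-small at scale $\lambda_i$, where $\eps_{i+1}=\eps_i^{3/2}$ and $\lambda_{i+1}=\eps_i\lambda_i$. Let $i$ be least such that $\lambda_i<1$. Then $\eps_i/\lambda_i=\eps_{i-1}^{1/2}/\lambda_{i-1}\le\eps_0^{1/2}$, so
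\[\int\log\bigl(1+|\hat{f_i}|^2\bigr)\le2\cE_1(\phi_i)+2\norm{u_i}^2\le4\eps_0^{1/2}.\]
If $f_i$ were not constant, the numbers $\hat{f_i}(\theta)$ with $\theta\ne0$ would be the conjugates of a nonzero algebraic integer, and their product would have modulus at least $1$. Since $1+x^2\ge2x$, the integral would be at least $\frac12\log2$. So $f_i$ is constant. It follows that $f$ differs from a constant by $\sum_{l<i}2^{-l}q_l$, which has norm at most $8\sqrt{\eps_0\lambda}$.
\end{proof}

\section{Integrating differences}

A function is \emph{$(C,\lambda)$-simple} if it lies within $\ell^1$ distance $C\lambda$ of a constant plus a signed sum of at most $C$ sawtooth functions. This section proves that simplicity passes from the differences of a function to the function itself.

\begin{proposition}\label{integrate}
For every $C$ there is a $C'$ with the following property. Let $\lambda$ be an integer with $C'\le\lambda<\sqrt p$, and let $f:G\to\ZZ$. If $\Delta_df$ is $(C,\lambda)$-simple for at least $\lambda/C$ values of $d$, then $f$ is $(C',\lambda)$-simple.
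\end{proposition}

The identity $\Delta_r\psi_{a,r}=1/p-\one_{\{a\}}$ determines $\psi_{a,r}$ up to a constant. It shows that, up to constants,
\begin{equation}\label{refine}
\psi_{a,-r}=-\psi_{a+r,r}\qquad\hbox{and}\qquad\psi_{a,r}=\sum_{l=0}^{q-1}\psi_{a+lr,qr}\quad(1\le q<p).
\end{equation}
It also gives $\norm{\Delta_{tr}\psi_{a,r}}_1\le2|t|$. Modulo $1$, a signed sum of sawtooth functions has the form $\xi x/p+c$, and we call $\xi\in G$ its \emph{slope}.

Suppose that Proposition~\ref{integrate} fails for some $C$, and take the ultraproduct of a sequence of counterexamples with $C'\to\infty$. For the rest of the section, $G$ denotes the ultraproduct of the groups. An \emph{internal} set or function is one given by a sequence of sets or functions. An internal set is \emph{large} if it has at least $c\lambda$ elements for some fixed $c>0$. By countable saturation, a countable cover of an internal set by internal sets has a finite subcover. Hence:
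\begin{equation}\label{sat}
\hbox{if countably many internal sets cover a large set, then one meets it in a large set.}
\end{equation}

Let $M$ be the group of internal functions, modulo those within $\ell^1$ distance $O(\lambda)$ of a constant. Let $\cP\le M$ be generated by the sawtooth functions, and $\cP_r$ by those of step $r$. We have $\Delta_df\in\cP$ for all $d$ in a large set $D$, and we shall reach a contradiction by showing that $f\in\cP$.

Two steps $r$ and $r'$ are \emph{commensurable} if $qr=q'r'$ for some fixed nonzero integers $q$ and $q'$. Write $r[0,\lambda]=\{0,r,\ldots,\lambda r\}$ and $H_r=\{tr:t=O(\lambda)\}$. For the commensurability class $\fc$ of $r$, put
\[\cP_\fc=\bigcup_{q}\cP_{qr},\qquad H_\fc=\bigcup_{q}q^{-1}H_r,\]
where $q$ runs over the fixed positive integers. These are groups that depend only on $\fc$; for $\cP_\fc$ this follows from \eqref{refine}. The quotient $G/H_\fc$ is torsion-free. We call $\fc$ \emph{thin} on a large set $D$ if no translate of any $r[0,\lambda]$ with $r\in\fc$ meets $D$ in a large set.

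\begin{lemma}\label{algebra}
The following statements hold.
\begin{itemize}
\item[i)] The map $a\mapsto\psi_{a,r}$ identifies the group ring $\ZZ[G/H_r]$ with $\cP_r$. If $d\notin H_\fc$, then $\Delta_d$ is injective on $\cP_\fc$.
\item[ii)] A large set is not covered by countably many cosets of groups $H_\fc$ with $\fc$ thin on it.
\item[iii)] Every class not containing $r'$ is thin on $r'[0,\lambda]$.
\item[iv)] The group $\cP$ is the direct sum of the groups $\cP_\fc$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The map is well defined because $\norm{\Delta_{tr}\psi_{a,r}}_1\le2|t|$. Consider a sum $\sum_ic_i\psi_{a_i,r}$ with $c_1\ne0$ and the $a_i$ distinct modulo $H_r$. For every fixed $k$, it varies by $o(1)$ over the $k\lambda$ steps on either side of $a_1$, and it jumps by $|c_1|+o(1)$ at $a_1$. So it is nonzero in $M$. If $d\notin H_\fc$, then $d$ has infinite order in $G/H_r$ for all $r\in\fc$, which gives the second statement.

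(ii) Since $H_r$ has index $q$ in $q^{-1}H_r$, each coset of $H_\fc$ is a countable union of translates of $r[0,\lambda]$. Now use \eqref{sat}.

(iii) The pairs $(t,t')\in[0,\lambda]^2$ with $a+tr=t'r'$ lie in a coset of a lattice of determinant $p>\lambda^2$, so they are collinear. If there are at least $c\lambda$ of them, then two differ by a bounded vector, and $r$ is commensurable with $r'$.

(iv) Suppose that $S_0+\cdots+S_k=0$, where $S_i\in\cP_{r_i}$ and the $r_i$ lie in distinct classes $\fc_i$. By (ii) and (iii), for each $i\ge1$ there is a $d_i\in r_i[0,\lambda]\setminus H_{\fc_0}$. The operator $\Delta_{d_1}\cdots\Delta_{d_k}$ annihilates $S_1,\ldots,S_k$ and is injective on $\cP_{\fc_0}$. So $S_0=0$.
\end{proof}

The next proof uses two familiar devices. One is the passage from slowly growing sumsets to a large Fourier coefficient, as in~\cite{GR}. The other is Lev's use of Kneser's theorem modulo the diameter of a set~\cite{Lev}.

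\begin{lemma}\label{onediff}
Let $F$ be an internal integer-valued function plus a signed sum of a fixed number of sawtooth functions. If $\Delta_dF=0$ in $M$ for all $d$ in a large set $D$, then $F\in\cP$.
\end{lemma}

\begin{proof}
The function $\Delta_dF$ has mean zero. So by \eqref{sat} we may assume that $\norm{\Delta_dF}_1=O(\lambda)$ uniformly on $D$. Modulo $1$, we have $\Delta_dF=\xi d/p$, where $\xi$ is the slope. If $\xi\ne0$, then each $d\in D$ is therefore $t\xi^{-1}$ with $t=O(\lambda)$ uniformly, and we may subtract $\psi_{0,\xi^{-1}}$ from $F$. After subtracting a constant, we may thus assume that $F$ is integer-valued with median $0$. Put $m=\norm F_1$. We may assume that $m/\lambda\to\infty$, since otherwise $F=0$ in $M$.

Let $B_t=\{d:\norm{\Delta_dF}_1\le t\}$, so that $B_t+B_{t'}\subseteq B_{t+t'}$. The mean of $\norm{\Delta_dF}_1$ over $G$ is at least $m$, so $B_{m/2}\ne G$. As $F$ is supported on at most $m$ points, the mean over any set $B$ is at least $m(1-m/|B|)$. Hence $|B_{m/2}|\le2m$. Applying the Cauchy--Davenport theorem to $\lfloor m/(2t)\rfloor$ copies of $B_t$ gives $|B_t|\le8t+1$ for $0<t\le m/2$. In particular,
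\begin{equation}\label{linear}
|kD|\le C_1k\lambda\qquad\hbox{for every fixed }k,
\end{equation}
where $kD$ is the $k$-fold sumset and $C_1$ does not depend on $k$.

By Parseval's identity,
\[\frac1{|kD|}\le\int|m_D|^{2k}\le\frac1p+\frac1{|D|}\max_{\theta\ne0}|m_D(\theta)|^{2k-2}.\]
Since $k$ is arbitrary, $\max_{\theta\ne0}|m_D(\theta)|=1-o(1)$. So half of $D$ lies in a progression of length $o(p)$. Replace $D$ by this half, translated so that its first element is $0$. The uniform bound on $\norm{\Delta_dF}_1$ persists, and so does \eqref{linear}. Now $D=rX$ for some step $r$, where $X\subseteq[0,l]$ is a set of integers with $0,l\in X$, $\gcd X=1$, and $l=o(p)$. Thus $|kX|=|kD|$ for fixed $k$.

Kneser's theorem~\cite{TV} implies that if a set $B\ni0$ generates a finite abelian group $H$, then $|kB|\ge\min(|H|,k|B|/2)$. Apply this to the image of $X$ in $\ZZ/l\ZZ$. Since $2kX\supseteq kX+\{0,l,\ldots,kl\}$, we get
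\[|2kX|\ge(k+1)\min\bigl(l,\;k(|X|-1)/2\bigr).\]
By \eqref{linear}, the minimum is $l$ for some fixed $k$. Then $kX$ meets every residue class modulo $l$, and $kX-kX\supseteq[0,l)$. As $l\ge|X|-1$ and $D$ is large, we conclude that $\norm{\Delta_{tr}F}_1=O(\lambda)$ uniformly for $0\le t\le\lambda$.

Choose $a\in G$ uniformly, and cut the sequence $a,a+r,\ldots,a+(p-1)r$ into $\lceil p/\lambda\rceil$ blocks of at most $\lambda$ consecutive terms. On each block, let $F'$ equal the value of $F$ at the first term. Then $\ex\norm{F-F'}_1=O(\lambda)$ and $\ex\norm{\Delta_rF'}_1=O(1)$. Fix an $a$ for which both norms are within a factor of three of these bounds. Since $F'$ is integer-valued, it is a constant plus a signed sum of $O(1)$ sawtooth functions of step $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{integrate}]
We use the identity
\begin{equation}\label{diff}
\Delta_{x-x'}=T_{-x'}(\Delta_x-\Delta_{x'}).
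\end{equation}
If some class is not thin on $D$, then \eqref{diff} lets us replace $D$ by a large subset of $r[0,\lambda]$ for some $r$. By Lemma~\ref{algebra}(iii), every class other than that of $r$ is then thin on $D$.

Let $\fc$ be thin on $D$, and let $\sigma(d)$ be the component of $\Delta_df$ in $\cP_\fc$. Then $\Delta_{d'}\sigma(d)=\Delta_d\sigma(d')$ for $d,d'\in D$. A torsion-free group of rank at most one is countable. So by Lemma~\ref{algebra}(ii), there are $d_1,d_2\in D$ that are linearly independent modulo $H_\fc$. Choose $r'\in\fc$ with $\sigma(d_1),\sigma(d_2)\in\cP_{r'}$. The group $\cP_{r'}$ is a free module over the ring of Laurent polynomials in $T_{d_1}$ and $T_{d_2}$, in which $\Delta_{d_1}$ and $\Delta_{d_2}$ are nonassociate primes. Hence $\sigma(d_1)=\Delta_{d_1}S_\fc$ for some $S_\fc\in\cP_\fc$. Since $\Delta_{d_1}$ is injective on $\cP_\fc$, it follows that $\sigma(d)=\Delta_dS_\fc$ for all $d\in D$.

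Only finitely many $S_\fc$ are nonzero. Otherwise, Lemma~\ref{algebra}(i) and (ii) would give a $d\in D$ for which $\Delta_df$ has infinitely many nonzero components. Put $F=f-\sum_\fc S_\fc$. If all classes are thin on $D$, then $\Delta_dF=0$ on $D$, and Lemma~\ref{onediff} finishes the proof.

In the remaining case, $D\subseteq r[0,\lambda]$ and each $\Delta_dF$ with $d\in D$ lies in some $\cP_{qr}$. By \eqref{sat}, we may shrink $D$ so that, for fixed $k$ and $q$, each $\Delta_dF$ is equal in $M$ to a signed sum of at most $k$ sawtooth functions of step $qr$. Passing to a residue class modulo $q$, we may also assume that $D-D\subseteq H_{qr}$. By \eqref{diff}, for $d\in D-D$ the coefficients of $\Delta_dF\in\ZZ[G/H_{qr}]$ have absolute sum at most $2k$.

Let $n=2k+1$, and suppose that both $d$ and $nd$ lie in $D-D$. As $T_d$ acts trivially on $\cP_{qr}$, we have $\Delta_{nd}F=n\Delta_dF$, and this forces $\Delta_dF=0$. The set of such $d$ is large. Indeed, the map $(x,y)\mapsto nx-y$ takes $O(\lambda)$ values on $D\times D$, so some fibre has at least $c\lambda$ elements, and two pairs in one fibre satisfy $n(x-x')=y-y'$. Lemma~\ref{onediff} again gives $F\in\cP$.
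\end{proof}

\section{The main argument}

The contribution to the norm from the Fourier coefficients of size about $\lambda$ is measured by
\[\cL_\lambda(f)=\int|\hat f|\min\bigl(|\hat f|/\lambda,\ \lambda/|\hat f|\bigr)^{1/2}.\]
A direct computation gives $\int_0^\infty\cL_\lambda(f)\,d\lambda/\lambda=4\normalg f$. We now show that a bound at a single scale is enough to produce difference operators that nearly annihilate $f$.

\begin{lemma}[Key lemma]\label{key}
For every $K\ge1$ there is a $C$ with the following property. Let $\lambda\ge C$, and let $f:G\to\ZZ$ satisfy $\cL_\lambda(f)\le K$. Then there are independent random variables $d_1,\ldots,d_j$ with $j\le C$, each taking any given value with probability at most $C/\lambda$, such that
\[\Pr\Bigl[\min_{c\in\RR}\norm{\Delta_{d_1}\cdots\Delta_{d_j}f-c}^2\le C\lambda\Bigr]\ge\frac12.\]
\end{lemma}

\begin{proof}
\emph{The decomposition.} Let $\phi=f_{\{|\hat f|>\lambda\}}$ and $h=f-\phi$. Then $\cE_\lambda(\phi)\ll K/\lambda$ and $\norm h^2\le K\lambda$. Define
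\[\rho_0=\frac{|\hat h|^{3/2}}{K\lambda^{1/2}},\qquad\rho=\frac12\sum_{n\ge1}\frac{\rho_0^{*n}}{n^2}.\]
Both functions are at most $\lambda$ and have integral at most $1$. Comparing coefficients gives $\rho*\rho\le7\rho$. We have $|\hat h|^2\le2K\lambda\rho$, and for $0<\beta<1$ the function $h^\beta=h_{\{|\hat h|\ge\beta\lambda\}}$ satisfies
\begin{equation}\label{tame}
|\hat{h^\beta}|\le2K\beta^{-1/2}\rho,\qquad\norm{h-h^\beta}^2\le K\beta^{1/2}\lambda.
\end{equation}

Let $\tau>0$ be a small constant, depending only on $K$, that we specify below. Take independent variables $d_1,\ldots,d_j$ as in Proposition~\ref{regular}. We claim that if $\eta$ is small enough in terms of $K$, and $\lambda\ge1/\eta$, then the displayed conclusion holds with $\lambda/\eta$ in place of $C\lambda$. This will prove the lemma. If the claim fails, there is a sequence of counterexamples with $\eta\to0$, $\lambda\to\infty$, and $j$ fixed. We work along this sequence.

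Write $f=\phi+z+u$, where
\[u=\Pi[h],\qquad z=\sum_{i=1}^jz_i,\qquad z_i=\Bigl(\chi_i\prod_{l<i}(1-\chi_l)\Bigr)[h].\]
Regularity gives $\int\chi_i(1-\chi_i)|\hat h|^2\le2K\eta\lambda$, and therefore
\begin{equation}\label{invariant}
\ex\norm{\Delta_{d_i}z_i}^2=o(\lambda),\qquad\norm{\chi_i[u]}^2=o(\lambda).
\end{equation}

\emph{Light functions.} We measure the distance between $v$ and $v'$ by $\lim\norm{v-v'}/\sqrt\lambda$. Call $v$ \emph{light} if $\norm{\chi_i[v]}^2=o(\lambda)$ for every $i$, and $v$ can be approximated arbitrarily well by functions $v'$ with $|\hat{v'}|\le O(1)\rho$. The light functions form a closed linear space. If $v$ is light and $|\hat w|\le|\hat v|$, then $w$ is light. By \eqref{tame} and \eqref{invariant}, $u$ is light. We show that every light $v$ has the following properties.
\begin{itemize}
\item[a)] For each $i$, we have $\ex|\langle T_{x+d_i}v,v\rangle|=o(\lambda)$ uniformly in $x$.
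\item[b)] If $\Phi:\RR\to\RR$ is a fixed Lipschitz function that vanishes and is differentiable at $0$, then $\Phi(v)$ is light.
\item[c)] There is a light $q:G\to\frac12\ZZ$ with $\norm{v-q}_\infty\le3/8$.
\end{itemize}

Since $\norm{v-\Pi[v]}\le\sum_i\norm{\chi_i[v]}$, we may take the approximations to be of the form $\Pi[v']$. So for (a) and (b) we may assume that $|\hat v|\le O(1)\Pi\rho$. Any function satisfying this bound is light, and it has $|\ex v(x+d_i)|\le\int\chi_i|\hat v|=o(1)$. By steadiness,
\begin{equation}\label{point}
\ex|v(x+d_i)|=o(1)\qquad\hbox{uniformly in }x.
\end{equation}
The function $x\mapsto\langle T_xv,v\rangle/\lambda$ satisfies the same Fourier bound, so \eqref{point} proves (a).

For (b), note that $v$ is bounded. Approximating $\Phi(t)/t$ uniformly by polynomials, we reduce to $\Phi(t)=t^n$ with $n\ge2$. The transform of $v^n$ is at most $O(1)\rho$, because $\rho*\rho\le7\rho$. The function $\chi_i[v^n]$ is uniformly $o(1)$ by \eqref{point}, and its $\ell^1$ norm is $O(\lambda)$. So the square of its $\ell^2$ norm is $o(\lambda)$.

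For (c), take $q=\frac12\lfloor2v+c\rfloor$ with a fixed $c\in[\frac14,\frac34]$. Only $O(\lambda)$ points have $|v|\ge1/16$. Hence for all but countably many $c$,
\[\lim_{t\to0}\ \lim\ \frac1\lambda\bigl|\{x:\operatorname{dist}(2v(x)+c,\ZZ)\le t\}\bigr|=0.\]
For such a $c$, smoothing the jumps shows that $q$ is a limit of functions $\Phi(v)$ as in (b).

\emph{Screens.} Let $R\ge1$ be fixed, let $v$ and $w$ be light with $\lim\norm w^2/\lambda>0$, and let $z'$ be a fixed multiple of $z$. We show that $(z',v,w)$ has an $(R,o(\sqrt\lambda))$-screen. The multiple plays no role, so take $z'=z$.

Fix an integer $n$ with $jn^{j-1}\log(2n+1)\le e^{-R}n^j/16$, and take independent copies $d_{i,1},\ldots,d_{i,n}$ of each $d_i$. For $\alpha\in Q=\{1,\ldots,n\}^j$, put
\[y_\alpha=\sum_id_{i,\alpha_i},\qquad z_\alpha=\sum_iT_{y_\alpha-d_{i,\alpha_i}}z_i.\]
The $i$th term of $z_\alpha$ does not depend on $\alpha_i$. So $\sum\gamma_\alpha z_\alpha$ is determined by the sums of $\gamma$ along the $jn^{j-1}$ axis-parallel lines of $Q$. Together with \eqref{invariant}, this gives condition (i) with probability $1-o(1)$.

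If $\alpha_i\ne\alpha'_i$, then $y_\alpha-y_{\alpha'}$ is a copy of $d_i$ plus an independent variable. The function $\tilde v=\min(1,v^2)$ is light by (b). By (a), with probability $1-o(1)$ we have
\[k_w(y_\alpha-y_{\alpha'})=o(1)\quad\hbox{and}\quad\langle T_{y_\alpha}\tilde v,T_{y_{\alpha'}}\tilde v\rangle=o(\lambda)\qquad\hbox{for all }\alpha\ne\alpha'.\]
The first estimate gives condition (iii). The second gives condition (ii), because \eqref{tele} implies that, for real numbers $x_\alpha$,
\[\Bigl|\sin\sum x_\alpha-\sum\sin x_\alpha\Bigr|\ll\sum_{\alpha\ne\alpha'}\min(1,|x_\alpha|)\min(1,|x_{\alpha'}|).\]

\emph{Reaching a small pair.} Let $\sigma>0$ be small in terms of $K$, and put $\ell=\log(1/\sigma)$, $\delta=\sigma^2/\lambda$, and $t=\sigma\lambda$. Then $\delta\norm u^2\le1$. By \eqref{Eprops}, we have $\cE_t(\phi)\le R\delta/8$ with $R=C_0K\ell/\sigma^2$ for an absolute constant $C_0$. Let $(\Gamma,w)$ be the $\kappa$-truncation of $b=2\pi u$, where $\kappa=400R\delta$. We show that if $\tau$ is small enough in terms of $K$ and $\sigma$, then
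\begin{equation}\label{firststep}
\norm w^2\ll K^2\sigma^2\ell\lambda.
\end{equation}

We may assume that $\norm w^2\ge\sigma^2\lambda$. Then $\hat{k_w}\le O_{K,\sigma}(1)\Pi\rho$, and \eqref{fourth} gives $\sum k_w^4=O_{K,\sigma}(\tau\lambda)$. Since $c_R(x)\le200R^2x^2+O_R(x^4)$ for $|x|\le1$, we obtain from \eqref{trunc} that
\[\delta\sum_xc_R\bigl(k_w(x)\bigr)\le\frac R2+O_{K,\sigma}(\tau)\le R.\]
The function $x-\sin x$ is $2$-Lipschitz and has absolute value at most $x^2$. Comparing $u$ with $\Pi[h^\beta]$, and using \eqref{tame} and \eqref{fourth}, we get
\[\norm{b-\sin(2\pi u)}^2\ll K\beta^{1/2}\lambda+K^4\beta^{-2}\tau\lambda.\]
This is at most $\sigma^2\lambda$ if $\beta$, and then $\tau$, are small enough. A screen exists, so Proposition~\ref{entropy} yields \eqref{firststep}.

By \eqref{firststep}, \eqref{trunc}, and \eqref{Eprops}, the pair $(\phi_0,u_0)=(\phi+u_\Gamma,u-u_\Gamma)$ is $\eps$-small at scale $\lambda_0=\sigma\lambda$ for some $\eps\ll K^2\sigma\ell^2$. We choose $\sigma$ so that $\eps\le\eps_0$. This fixes $\sigma$ and $\tau$ in terms of $K$ alone.

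\emph{Iteration.} We have $f=\phi_0+z+u_0$ with $u_0$ light. Apply Lemma~\ref{improve}, taking $q$ from (c). The functions $s$, $s_\Gamma$, and $w$ in that lemma are light. So the required screen exists unless $\norm w^2=o(\lambda)$, and the new function $u'$ is again light. The step can therefore be repeated any fixed number $n$ of times. We obtain integer-valued functions
\[f_n=\phi_n+2^nz+u_n\qquad\hbox{with}\qquad\norm{f_n-2^nf}^2=O(\lambda),\]
where $(\phi_n,u_n)$ is $\eps_n$-small at a scale $\lambda_n$ that is a fixed multiple of $\lambda$. Here $\eps_n=\eps_0^{(3/2)^n}$, and we fix $n$ so that $4^{j+1}\eps_n\le\eps_0$.

Put $\Delta=\Delta_{d_1}\cdots\Delta_{d_j}$. It multiplies Fourier transforms by a function of modulus at most $2^j$. By \eqref{invariant}, $\norm{\Delta z}^2=o(\lambda)$ with probability $1-o(1)$. In that event, the pair $(\Delta\phi_n,\ \Delta u_n+2^n\Delta z)$ is $\eps_0$-small at scale $\lambda_n$. By Proposition~\ref{gap}, $\Delta f_n$ lies within distance $O(\sqrt\lambda)$ of a constant, and hence so does $\Delta f$. This contradicts the choice of the sequence.
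\end{proof}

The key lemma and Proposition~\ref{integrate} apply to all integer-valued functions, and so does their consequence.

\begin{theorem}[Generalized main theorem]\label{general}
For every $K\ge1$ there is an $L$ with the following property. If $L\le N\le p$ and $f:G\to\ZZ$ satisfies $\normalg f\le K\log N$, then $\norm{f-S}_1\le N$ for some integer-valued $S$ that is a constant plus a signed sum of at most $L$ sawtooth functions.
\end{theorem}

\begin{proof}
By averaging, some $\lambda\in[N^{1/6},N^{1/3}]$ has $\cL_\lambda(f)\le24K$. Rounding $\lambda$ up to an integer at most doubles $\cL_\lambda(f)$, and leaves $\lambda<\sqrt p$. Take $C$ and $d_1,\ldots,d_j$ from Lemma~\ref{key}. Suppose that an integer-valued function lies within $\ell^2$ distance $\sqrt{C\lambda}$ of a constant. Then it lies within $\ell^2$ distance $2\sqrt{C\lambda}$, and hence within $\ell^1$ distance $4C\lambda$, of the nearest integer constant. So $\Delta_{d_1}\cdots\Delta_{d_j}f$ is $(4C,\lambda)$-simple with probability at least $1/2$.

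Suppose now that $\Delta_{d_1}\cdots\Delta_{d_i}f$ is $(C_i,\lambda)$-simple with probability at least $1/C_i$. Then with probability at least $1/(2C_i)$ over $d_1,\ldots,d_{i-1}$, it is $(C_i,\lambda)$-simple for at least $\lambda/(2CC_i)$ values of $d_i$. By Proposition~\ref{integrate}, our supposition holds for $i-1$, with a larger constant. By descending induction, $\norm{f-S}_1=O_K(\lambda)$, where $S$ is a constant plus a signed sum of $O_K(1)$ sawtooth functions.

The slope of $S$ is zero, for otherwise $S$ would have $\ell^1$ distance at least $p/10$ from every integer-valued function. So $S$ is constant modulo $1$. We can make it integer-valued by adding a constant, and this at most doubles the error.
\end{proof}

Theorem~\ref{main} follows when $N$ is large: we may assume that $\eps\le1$, and we apply Theorem~\ref{general} with $N^\eps$ and $K/\eps$ in place of $N$ and $K$. When $N$ is bounded it is trivial, since a single point is a progression.

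\begin{proof}[Proof of Theorem~\ref{cons}]
We work along a sequence of counterexamples. By \eqref{refine}, a signed sum of a fixed number of sawtooth functions can be written as a constant plus $\sum_iS_i$, where
\[S_i=\sum_lc_{il}\psi_{a_{il},r_i},\]
the $c_{il}$ are fixed integers, and the steps $r_i$ are pairwise incommensurable. Let $\alpha_{il}=a_{il}r_i^{-1}/p\in\RR/\ZZ$. If $r_i\theta=m/p$ with $0<|m|<p/2$, then
\begin{equation}\label{transform}
\hat{S_i}(\theta)=-\frac{Q_i(m)}{1-e(m/p)},\qquad\hbox{where }Q_i(m)=\sum_lc_{il}e(m\alpha_{il}).
\end{equation}
The \emph{weight} of a set of indices $l$ is the sum of the corresponding $c_{il}$.

Suppose that $\sum_iS_i$ lies within $\ell^1$ distance $o(p)$ of a constant. For fixed $m\ne0$ and $r_i\theta=m/p$, incommensurability gives $\hat{S_{i'}}(\theta)=o(p)$ for all $i'\ne i$. Hence $Q_i(m)=o(1)$. A finitely supported measure on $\RR/\ZZ$ is zero if all its Fourier coefficients at $m\ne0$ vanish. Therefore, for each $i$,
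\begin{equation}\label{weights}
\hbox{the indices $l$ for which $\alpha_{il}$ tends to a given limit have weight zero.}
\end{equation}
In particular $\sum_lc_{il}=0$, and $S_i$ is a constant plus a signed sum of $O(1)$ indicators of progressions of length $o(p)$.

This proves (ii). Indeed, when $N=o(p)$ the function $S$ of Theorem~\ref{main} has $\norm S_1=o(p)$, and the remaining constant is then an integer of size $o(1)$. It also proves (iii). The steps of $\{bx/p\}$ and $\{(b+1)x/p\}$ are incommensurable with $1$, and each progression contributes zero to $\sum_lc_{il}$. So in the difference between $\one_{A_0}$ and a signed sum of progressions, the class of $1$ has $\sum_lc_{il}\ne0$.

For (i), we may assume that $\normalg{\one_A}\le\log N$. Fix a small $\eps>0$ and write $\one_A=c+\sum_iS_i+E$ with $\norm E_1\le N^\eps$. Since $\one_A$ has $\ell^1$ distance $N$ from the constants, one of the $S_i$, say $S_1$, has distance at least a fixed multiple of $N$ from them. Let $U$ be the set of $\theta$ for which $r_1\theta=m/p$ with $pN^{\eps-1}\le|m|\le pN^{-2\eps}$. Then $\int_U|\hat E|=o(1)$.

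For $i\ne1$, write $r_i\theta=m'/p$ with $|m'|<p/2$. The pairs $(m,m')$ lie in a lattice of determinant $p$ whose shortest nonzero vector has length $\mu\to\infty$. The number of nonzero lattice points in $[-M,M]^2$ is $O(M^2/p+M/\mu)$. Summing over dyadic $M$ between $p/N$ and $p$, we get
\[\int_U\min\bigl(|\hat{S_1}|,|\hat{S_i}|\bigr)=O\Bigl(1+\frac{\log N}\mu\Bigr)=o(\log N).\]
Dropping the subscript $1$ and using \eqref{transform}, we conclude that
\begin{equation}\label{lower}
\normalg{\one_A}\ge\frac1\pi\sum_{pN^{\eps-1}\le m\le pN^{-2\eps}}\frac{|Q(m)|}m-o(\log N).
\end{equation}

Cut the range of $m$ at the reciprocals of the nonzero distances between the points $\alpha_l$. This leaves a fixed number of intervals $[M,M')$, and we may ignore those with $M'/M$ bounded. For each remaining interval, the $\alpha_l$ fall into clusters of diameter at most $1/M'$ and at mutual distance at least $1/M$. Some cluster has nonzero weight, since otherwise $S_1$ would lie within $\ell^1$ distance $O(p/M)=o(N)$ of a constant. By partial summation,
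\[\sum_{M\le m<M'}\frac{e(m\beta)}m=\begin{cases}\log(M'/M)+O(1)&\hbox{if }\operatorname{dist}(\beta,\ZZ)\le1/M',\\O(1)&\hbox{if }\operatorname{dist}(\beta,\ZZ)\ge1/M.\end{cases}\]
Testing $Q(m)$ against $e(-m\alpha)$, with $\alpha$ in a cluster of nonzero weight, shows that the interval contributes at least $\log(M'/M)-O(1)$ to the sum in \eqref{lower}. So $\normalg{\one_A}\ge(1-3\eps-o(1))\frac1\pi\log N$, and the first bound follows.

Now let $N=o(p)$. Move each $\alpha_l$ to a representative of its cluster, which changes the contribution of the interval by $O(1)$. By \eqref{weights}, at least two clusters of nonzero weight tend to a common limit. Among the clusters of nonzero weight with this limit, let $\alpha$ and $\alpha'$ represent the first and the last, and let $\varsigma$ and $\varsigma'$ be the signs of their weights. Let $\Phi_n$ be the $n$th Fej\'er mean of
\[x\mapsto\frac{\varsigma+\varsigma'e(x)}{|\varsigma+\varsigma'e(x)|}.\]
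Then $|\Phi_n|\le1$, and its Fourier coefficients at $0$ and $1$ tend to $2\varsigma/\pi$ and $2\varsigma'/\pi$ as $n\to\infty$. For fixed $n$, test $Q(m)$ against the conjugate of $e(m\alpha)\Phi_n(m(\alpha'-\alpha))$. Among the points $\alpha+k(\alpha'-\alpha)$ with $|k|\le n$, only $\alpha$ and $\alpha'$ lie at distance less than $1/M$ from a representative of nonzero weight, and neither lies that close to any other representative. So the interval contributes at least $(4/\pi-O(1/n))\log(M'/M)-O_n(1)$. As $n$ and $\eps$ are arbitrary, \eqref{lower} gives the second bound.
\end{proof}

\paragraph{Concluding remarks.}
We used compactness in Proposition~\ref{integrate} and in Lemma~\ref{key}, so the proof gives no explicit bound on $L$. It would be interesting to know whether a bound exponential in $K/\eps$ holds. Theorem~\ref{cons} determines only the leading term of the minimum. We have not decided whether an interval is an exact minimizer.

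\paragraph{Related work.}
Splitting off an average while keeping track of integrality goes back to the quantitative idempotent theorem of Green and Sanders~\cite{GS}. C.~Beke, Goh, Hatami, S.~Jaffe, and D.~Naylor~\cite{BGHJN} used the averaging argument of \cite{GH} to characterize the idempotent Schur multipliers. Their paper contains a sharper version of the subset lemma, and describes G.~Carenini's application of the method to groups. The resulting bounds are of the form $\exp(O(\normalg f^4))$, which exceeds $p$ when the norm has order $\log p$. Proposition~\ref{entropy} can be viewed as an entropic relative of the pigeonhole arguments behind Siegel's lemma and J.~Beck's partial colouring method~\cite{Beck}.

\end{document}
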